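# A proof of Sharifi's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sharifi conjectured that the map sending Manin symbols to Steinberg symbols of cyclotomic units identifies the Eisenstein quotient of the homology of $X_1(M)$ with $K_2(\mathbb Z[\mu_M])$, and that its inverse is given by the Galois action on homology. We prove the conjecture as originally formulated, and extend it to arbitrary tame level and to $p=3$. In particular we prove the McCallum–Sharifi conjecture for every odd prime.

## 1. Introduction

Chi, Liu and Nie [CLN] used the unbounded denominators theorem [CDT] to prove the conjectures of Manin and Stevens. Stevens' conjecture identifies the lattice that $H_1(X_1(M),\mathbb Z)$ cuts out in the homology of an elliptic curve, a question that has content only at Eisenstein primes. Sharifi's conjecture describes the Eisenstein quotient of $H_1(X_1(M),\mathbb Z_p)$ itself, with its Galois action, in terms of cyclotomic fields. It is an explicit refinement of the Iwasawa main conjecture [S1, FKS].

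### 1.1. Statement

Let $p$ be an odd prime, $M\ge5$, $\zeta=e^{2\pi i/M}$ and $F=\mathbb Q(\zeta)$. Identify $\Delta_M=(\mathbb Z/M)^\times$ with $\operatorname{Gal}(F/\mathbb Q)$ by $a\mapsto\sigma_a$. Write $\kappa$ for the $p$-adic cyclotomic character, $\omega$ for its reduction, and $D_v\subset G_{\mathbb Q}$ for a decomposition group at a prime $v$. We trivialize $\mathbb Z_p(1)$ by $(e^{2\pi i/p^n})_n$.

Fix an even character $\theta:\Delta_M\to\overline{\mathbb F}_p^\times$. Let $R=R_M$ be the corresponding local factor of $\mathbb Z_p[\Delta_M]$. A subscript $\theta$ means tensor product with $R$ over $\mathbb Z_p[\Delta_M]$. We write $[a]$ and $[s]$ for the images in $R$ of $a\in\Delta_M$ and $s\in G_{\mathbb Q}$. Our hypothesis is
$$\theta\ne1,\qquad \theta\neq\omega^2,\qquad \theta|_{D_p}\ne\omega|_{D_p}.\tag{H}$$

Let $Y=Y_1(M)/\mathbb Q$ classify pairs $(E,P)$ with $P$ a point of order $M$, and let $X$ be its compactification. The correspondences
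$$\langle a\rangle(E,P)=(E,aP),\qquad T_\ell(E,P)=\sum_{|C|=\ell}(E/C,P)\quad(\ell\nmid M),$$
and the transposes $U_v^*$ of $U_v$ for $v\mid M$, act covariantly on homology. We let $[a]$ act as $\langle a\rangle$. The Eisenstein ideal $I$ is generated by all $T_\ell-\ell-\langle\ell\rangle$ and $U_v^*-1$. Put
$$\mathcal P=\mathcal P_M=H_1(X,\mathbb Z_p)^+_\theta/I,\qquad \mathcal K=\mathcal K_M=(K_2(\mathbb Z[\zeta])\otimes\mathbb Z_p)_\theta .$$
The group $\mathcal K$ is finite.

**The map $\varpi$.** The Manin symbol $[m:n]$ is the path $\gamma\{0,\infty\}$, where $\gamma\in\mathrm{SL}_2(\mathbb Z)$ has bottom row $(m,n)$ modulo $M$. The rule of Busuioc [Bu] and Sharifi [S1],
$$\varpi[m:n]=\{1-\zeta^m,\,1-\zeta^n\}\qquad(m,n\ne0),$$
respects Manin's relations and carries $H_1(X,\mathbb Z_p)_\theta$ into $\mathcal K$. It induces $\varpi:\mathcal P\to\mathcal K$ (see [SV, S4]).

**The map $\Upsilon$.** Assume $p\mid M$ and (H). Let $\mathfrak g=g_{0,1/M}\in\mathcal O(Y)^\times\otimes\mathbb Q$ be the Siegel unit [Ka, §1]. For $x\in H_1(Y,\mathbb Z_p)_\theta$ put
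$$\operatorname{Eis}(x)=\sum_{a\in\Delta_M}\Big(\frac1{2\pi i}\int_{\langle a\rangle x}d\log\mathfrak g\Big)[a]^{-1}.$$
Let $F_\infty=\mathbb Q(\mu_{Mp^\infty})$ and $\mathcal G=\mathcal G_M=\operatorname{Gal}(\overline{\mathbb Q}/F_\infty)$. Class field theory gives a surjection $\rho:\mathcal G\to\mathcal K$ (§2). If $\operatorname{Eis}(x)=1$, then $g\mapsto(g-1)x$ induces a homomorphism $\beta:\mathcal G\to\mathcal P$, and $\Upsilon:\mathcal K\to\mathcal P$ is defined by $\beta=\Upsilon\circ\rho$. We justify this definition in §4. It is the definition of [S4], apart from a Fricke twist, which transposes the Hecke operators and inverts $\theta$.

**Theorem A.** *If $p\mid M$ and $\theta$ satisfies* (H), *then $\varpi:\mathcal P_M\to\mathcal K_M$ and $\Upsilon:\mathcal K_M\to\mathcal P_M$ are mutually inverse isomorphisms.*

Sharifi's conjecture ([S1], [FK], [S3, Conj. 3.1.9]) is this statement for $M=Np^r$ with $p\nmid N$, in the limit over $r$. Besides (H), it assumes that $p\ge5$, that $p\nmid\varphi(N)$, and that $N$ divides the conductor of $\theta$. We need none of these three assumptions.

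**Corollary B** (McCallum–Sharifi conjecture, [MS], [S2, Conj. 1]). *For every odd prime $p$ and $r\geq1$, the group $(K_2(\mathbb Z[\mu_{p^r}])\otimes\mathbb Z_p)^+$ is generated by the plus parts of Steinberg symbols of cyclotomic $p$-units.*

**Corollary C.** *If $p\nmid M$ and $\theta\ne1$, then $\varpi:\mathcal P_M\to\mathcal K_M$ is an isomorphism.*

The conjecture has since been extended to the characters excluded by (H) [SV, S4]. We do not treat those components.

### 1.2. Previous results

That $\varpi$ kills $I$ is due to Fukaya–Kato [FK], Sharifi–Venkatesh [SV], Lecouturier–Wang [LW] and Xu (see [S4]).

The best general result on the conjecture itself is the identity $\xi'\Upsilon\varpi=\xi'$ of Fukaya and Kato [FK, FKS]. Here $\xi'$ is the derivative of the relevant Kubota–Leopoldt function $\xi$. The identity gives the conjecture, up to $p$-torsion, if $\xi$ has no multiple zeros, which is not known. Further conditional results are in [FK] and [WWE]. Ohta [Oh] proved that $\Upsilon$ is an isomorphism under hypotheses like the original ones. The surjectivity of $\varpi$ has remained open even for $M=p$ [S4], although it can be checked for individual primes [S2].

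### 1.3. Method

The proof has three steps.

1. On paths ending at the cusp $\infty$, the map $\varpi$ fails to be Eisenstein. We compute the failure exactly, using the method of [SV] (§3).
2. We apply the principle of [CLN], which goes back to Yin, to $\mu_p$-covers of $Y$. This determines the shape of the Galois action on $H_1(Y)/I$ at every level, and shows that $\Upsilon$ is onto (§4). With step 1 it gives $c(g)\,(\varpi\beta(g)-\rho(g))=0$, where $c$ is the Kummer character of $1-\zeta$ (§5).
3. We remove the factor $c(g)$ by deforming at auxiliary primes (§6). This step avoids the conjectures of Vandiver and Greenberg. It uses transverse Selmer conditions in the manner of Kolyvagin and Mazur–Rubin [MR].

## 2. Cyclotomic fields

Except in §3 and the proofs of the corollaries, we assume $p\mid M$ and (H). Let $\iota$ be complex conjugation. Let $\mathfrak G_M$ be the Galois group of the maximal extension of $\mathbb Q$ unramified outside $M\infty$. Frobenius elements are arithmetic. We use the standard duality theorems of Galois cohomology [NSW, Ne].

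Put $\eta(s)=[s]\kappa(s)^{-1}$. Call a continuous homomorphism $b$ from $\mathcal G$ to a finitely generated $R$-module *equivariant* if $b(sgs^{-1})=\eta(s)b(g)$ for all $s\in G_{\mathbb Q}$. Call it *unramified* if it kills all inertia subgroups of $\mathcal G$. For equivariant $b$ we have $b(g\iota g^{-1}\iota)=2b(g)$. Hence
$$b(\mathcal G_{M'})=b(\mathcal G_M)\qquad\text{whenever }M\mid M'.\tag{2.1}$$

Let $\mathfrak X$ be the Galois group of the maximal unramified abelian pro-$p$ extension of $F_\infty$. By Tate [Ta], $\mathcal K=H^2(\mathbb Z[\zeta,1/p],\mathbb Z_p(2))_\theta$. The local terms at $p$ vanish because $\theta\neq\omega$ on $D_p$. Poitou–Tate duality therefore gives the standard isomorphism (see [S4])
$$\mathcal K\cong\mathfrak X(1)\otimes_{\mathbb Z_p[[\operatorname{Gal}(F_\infty/\mathbb Q)]]}R.\tag{2.2}$$
This defines the surjection $\rho:\mathcal G\to\mathcal K$. It is equivariant and unramified, and every equivariant unramified homomorphism factors uniquely through it by an $R$-linear map. For $M\mid M'$, the norm $\mathrm N:\mathcal K_{M'}\to\mathcal K_M$ satisfies $\mathrm N\rho_{M'}=\rho_M$ on $\mathcal G_{M'}$.

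Let $u$ be the image of $1-\zeta$ in $\mathcal E=(\mathbb Z[\zeta,1/M]^\times\otimes\mathbb Z_p)_\theta$. Write $k_y:\mathcal G\to\mathbb Z_p$ for the Kummer character of $y\in\mathcal E$, and put
$$c(g)=c_M(g)=\sum_{a\in\Delta_M}k_{\sigma_au}(g)\,[a]^{-1}\in R .$$

The isomorphism (2.2) depends on sign conventions, through one universal sign. We fix it so that the next formula holds with a plus sign. It is then the sign of [FK] (Remark 7.1).

**Lemma 2.1.** *Let $g\in\mathcal G$. If a prime $\ell$ has a Frobenius element close enough to $g$ in $\mathfrak G_M$, then $(\ell-1)\{u,\ell\}=c(g)\rho(g)$ in $\mathcal K$.*

*Proof.* Put $\mathbb D=\mathbb Q_p/\mathbb Z_p(-1)$. The characters of $\mathcal K$ are given by classes $b\in H^1(\mathbb Z[\zeta,1/p],\mathbb D)$ that are trivial above $p$, and $\langle b,\rho(g)\rangle=\pm b(g)$. Represent these finitely many classes by cocycles, all killed by some $p^n$. We may assume $\ell\equiv1\pmod{Mp^n}$.

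The characters of $(K_2(\mathbb Z[\zeta,1/\ell])\otimes\mathbb Z_p)_\theta$ are given by compactly supported classes. These are pairs $(b,(a_\lambda)_{\lambda\mid\ell})$ with $a_\lambda\in\mathbb D$ and $b(\mathrm{Fr}_\lambda)=(\ell^{-1}-1)a_\lambda$. Restriction to $\mathcal K$ forgets the $a_\lambda$. We have
$$(\ell-1)\cdot(b,(a_\lambda))=(0,(-b(\mathrm{Fr}_\lambda))).$$
By local duality, the right side pairs with an element of $K_2$ through its tame symbols at the primes $\lambda$. The tame symbol of $\{u,\ell\}$ at $\lambda$ is $u\bmod\lambda$, and its $(\ell-1)/p^n$-th power is $k_u(\mathrm{Fr}_\lambda)$ modulo $p^n$. So $(\ell-1)\{u,\ell\}$ lies in $\mathcal K$, and with a universal sign
$$\langle b,(\ell-1)\{u,\ell\}\rangle=\pm\sum_{\lambda\mid\ell}k_u(\mathrm{Fr}_\lambda)\,b(\mathrm{Fr}_\lambda).$$

The $\mathrm{Fr}_\lambda$ approximate the elements $sgs^{-1}$, where $s$ runs through lifts of $\Delta_M$. Finally,
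$$\sum_sk_u(sgs^{-1})\rho(sgs^{-1})=\sum_sk_{s^{-1}u}(g)[s]\rho(g)=c(g)\rho(g).\qquad\square$$

**Lemma 2.2.** *The set $c(\mathcal G)$ is the ideal $\operatorname{Fitt}_RH^2(\mathfrak G_M,R(\eta^{-1}))$.*

*Proof.* The kernel of $F^\times/p\to F_\infty^\times/p$ is generated by roots of unity, so it has trivial $\theta$-part. Hence the Kummer map $\mathcal G\to\operatorname{Hom}(\mathcal E,\mathbb Z_p)=\operatorname{Hom}_R(\mathcal E,R)$ is onto, and
$$c(\mathcal G)=\{\phi(u):\phi\in\operatorname{Hom}_R(\mathcal E,R)\}.$$

This ideal is computed by [BKS, Thm. 7.5], which is unconditional for abelian fields by Burns–Greither [BG]. Apply that theorem to $F^+/\mathbb Q$, with $S$ the set of places dividing $M\infty$, $V=\{\infty\}$, and $T=\{\ell\}$ where $\theta(\ell)\ne\omega(\ell)$. This $T$ has no effect on $\theta$-parts, and the Rubin–Stark element is a unit multiple of $u$.

The theorem says that our ideal is the first Fitting ideal of the transposed Selmer group of $\mathbb G_m$. Since $\theta\neq1$, the $\theta$-part of that group is $R\oplus H^2(\mathbb Z[\zeta,1/M],\mathbb Z_p(1))_\theta$. Now apply Shapiro's lemma. $\square$

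## 3. Hecke operators and $\varpi$

In this section we assume only that $\theta\ne1$. Extend $\varpi$ to $H_1(X,\text{cusps})$, with values in $(K_2(F)\otimes\mathbb Z_p)_\theta$, by putting $\varpi[0:n]=\varpi[n:0]=0$. The degenerate cases of Manin's relations hold because $\varpi[n:\pm n]=0$. Define a homomorphism $w$ on cuspidal divisors by $w(\langle a\rangle\infty)=\sigma_au$, with $w$ trivial at all other cusps.

For a prime $v$, define maps from level $Mv$ to level $M$ as follows. Put $\mathrm{pr}_1(E,P)=(E/\langle MP\rangle,P)$. If $v\nmid M$, put $\mathrm{pr}_2(E,P)=(E,P_M)$, where $P_M$ is the $M$-part of $P$. If $v\mid M$, put $\mathrm{pr}_2=0$. On homology let $\mathrm{pr}=\mathrm{pr}_1-\mathrm{pr}_2$.

**Proposition 3.1.**

(a) *For $\ell\nmid M$ and $x\in H_1(X,\mathrm{cusps})$,*
$$\varpi\big((T_\ell-\ell-\langle\ell\rangle)x\big)=(\ell-\sigma_\ell)\{w(\partial x),\ell\}.$$

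(b) *On $H_1(X)$ we have $\varpi U_v^*=\varpi$ for $v\mid M$.*

(c) *On $H_1(X_1(Mv))$ we have $\mathrm N\circ\varpi_{Mv}=\varpi_M\circ\mathrm{pr}$.*

The new point is the right side of (a). Parts (b) and (c) are known [FK, LW, S4], and we include them to fix conventions.

*Proof.* **Lattices.** The curve $Y(\mathbb C)$ is the quotient by $\mathrm{GL}_2(\mathbb Q)^+$ of the set of triples $(\Lambda,\chi,\tau)$. Here $\Lambda\subset\mathbb Q^2$ is a lattice, $\chi$ is a character of $\Lambda$ of order $M$, and $\tau$ lies in the upper half-plane. The elliptic curve is $\operatorname{Hom}(\Lambda,S^1)$, with complex structure given by $\tau$, and $P=\chi$. The standard pair is $\Lambda=\mathbb Z^2$, $\chi(m,n)=\zeta^n$.

Two lines $r,r'\in\mathbb P^1(\mathbb Q)$ give a path $(\Lambda,\chi;r,r')$ between cusps. The operator $T_\ell$ sums over the sublattices of index $\ell$, and $\langle\ell\rangle$ replaces $\Lambda$ by $\ell\Lambda$.

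**Symbols on a torus.** Invert $2$ in all $K$-groups and write $K_1$ additively. Let $s(z)$ be one half of the class of $2-z-z^{-1}$. Then $s(z^{-1})=s(z)$ and $\sum_{\epsilon^\ell=1}s(\epsilon z)=s(z^\ell)$. In the $\theta$-part, $\varpi[m:n]=\{s(\zeta^m),s(\zeta^n)\}$ for $m,n\neq 0$.

Let $\mathbb Q(\Lambda)$ be the function field of the torus with characters $z^\lambda$, $\lambda\in\Lambda$. Choose vectors $\lambda_0\in r,\lambda_1,\dots,\lambda_k\in r'$ such that consecutive ones form bases of $\Lambda$. Put
$$\Phi_\Lambda=\sum_i\{s(z^{\lambda_{i+1}}),s(z^{\lambda_i})\}\in K_2(\mathbb Q(\Lambda)).$$
If $(\lambda,\mu)$ is a basis of $\Lambda$ with $\lambda\in r$, let $(r)_\Lambda$ denote the function $s(z^\mu)$ on the divisor $z^\lambda=1$. It does not depend on the basis.

The tame symbols of $\Phi_\Lambda$ along the divisors of the torus telescope to $(r')_\Lambda-(r)_\Lambda$, up to a fixed sign. An element with no tame symbols lies in $H^0(\mathbb G_m^2,K_2)$. That group is generated by symbols whose entries are rational constants or monomials. Call such an element *negligible*.

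**Specialization.** Let $F'$ be the fraction field of $\operatorname{Sym}(F^2)$, so that each nonzero $\lambda\in\mathbb Q^2$ is an element of $F'^\times$. The map $K_2(F)\to K_2(F')$ is injective. Embed $\mathbb Q(\Lambda)$ in $F'((t))$ by $z^\lambda\mapsto\chi(\lambda)e^{t\lambda}$. Replacing both entries of a symbol by their leading coefficients gives a homomorphism $\mathrm{sp}_\chi$ to $K_2(F')$.

A negligible element specializes to a sum of symbols of rational numbers and roots of unity. This sum has trivial $\theta$-part, since $\theta$ is even and nontrivial.

The leading coefficient of $s(z^\lambda)$ is $s(\chi(\lambda))$ if $\chi(\lambda)\ne1$, and is $\lambda$ otherwise. Terms of the second kind cancel at the interior vectors of the chain. Therefore
$$\mathrm{sp}_\chi\Phi_\Lambda=\widetilde\varpi+B_\Lambda(r')-B_\Lambda(r),\tag{3.1}$$
where $\widetilde\varpi\in K_2(F)$ has $\theta$-part $\varpi(\Lambda,\chi;r,r')$. The boundary term is $B_\Lambda(r)=\{\lambda,s(\chi(\mu))\}$ if $\chi(\lambda)=1$, and $B_\Lambda(r)=0$ otherwise.

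**Proof of (a).** We claim that
$$\sum_{[\Lambda:\Lambda']=\ell}\Phi_{\Lambda'}-\ell\,\Phi_\Lambda-\Phi_{\ell\Lambda}\in K_2(\mathbb Q(\Lambda))\tag{3.2}$$
is negligible. The sublattices are $\langle\lambda,\ell\mu\rangle$ and $\langle\ell\lambda,\mu+j\lambda\rangle$ for $0\le j<\ell$. On the divisor $z^\lambda=1$, the line $r$ contributes
$$s(z^{\ell\mu})+\ell s(z^\mu)-\ell s(z^\mu)-s(z^{\ell\mu})=0.$$
On the divisor $z^\lambda=\epsilon$, with $\epsilon$ of order $\ell$, it contributes $\sum_js(\epsilon^jz^\mu)-s(z^{\ell\mu})=0$. The same holds for $r'$, which proves the claim.

Now specialize (3.2). If $\chi(\lambda)\neq1$, there are no boundary terms at $r$. If $\chi(\lambda)=1$, put $y=s(\chi(\mu))$. The boundary terms at $r$ add up to
$$\{\lambda,\sigma_\ell y\}+\ell\{\ell\lambda,y\}-\ell\{\lambda,y\}-\{\ell\lambda,\sigma_\ell y\}=(\ell-\sigma_\ell)\{\ell,y\}.$$
The $\theta$-part of $y$ is the value of $w$ at this cusp. This proves (a).

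**Proof of (b) and (c).** Let $\Lambda\subset\Lambda'$ have index $v$. The transfer takes $(r)_{\Lambda'}$ to $(r)_\Lambda$, so $\mathrm N\Phi_{\Lambda'}-\Phi_\Lambda$ is negligible. Transfer commutes with base change. For constant field extensions it also commutes with taking leading coefficients. Hence, up to the specialization of a negligible element,
$$\sum_{\chi'}\mathrm N\,\mathrm{sp}_{\chi'}\Phi_{\Lambda'}=\mathrm{sp}_\chi\Phi_\Lambda,\tag{3.3}$$
where $\chi'$ runs through the extensions of $\chi$ to $\Lambda'$ up to conjugacy over $F$. Closed cycles can be represented by paths $\{0,\gamma0\}$, for which all boundary terms in (3.3) vanish.

For (b), take the unique $\Lambda'$ on which the extensions of $\chi$ still have order $M$. The sum over these extensions is $U_v^*$.

For (c), start with $\chi'$ of order $Mv$ and put $\Lambda=\chi'^{-1}(\mu_M)$. The extensions of $\chi'|_\Lambda$ are the conjugates of $\chi'$ and, if $v\nmid M$, the $M$-part of $\chi'$. $\square$

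For example, $(T_2-2-\langle2\rangle)[0:1]=[1:2]$. In this case (a) reads $\{1-\zeta,1-\zeta^2\}=(2-\sigma_2)\{1-\zeta,2\}$, which is the Steinberg relation for $\frac{1-\zeta}2+\frac{1+\zeta}2=1$.

## 4. The Galois action

Put $H=H_1(Y,\mathbb Z_p)_\theta$, $\bar H=H/IH$ and $V=\bar H\otimes_Rk$, where $k$ is the residue field of $R$. We use the following form of [CDT, Thm. 1.0.1 and Rem. 6.3.1].

> Let $f$ be holomorphic on the upper half-plane, invariant under a finite-index subgroup of $\mathrm{SL}_2(\mathbb Z)$, and meromorphic at the cusps. If its Fourier coefficients at one cusp are algebraic integers, then $f$ is invariant under a congruence subgroup.

Arguments related to the next one appear in [CLN] and, for rational torsion points, in [N+].

**Proposition 4.1.** *There is $x_0\in V$ on which $D_p$ acts by $\omega$, such that $V=k[G_{\mathbb Q}]x_0$.*

*Proof.* **Expansions of covers.** Let $\psi\in H^1(Y_{\overline{\mathbb Q}},\mu_p)$. Fix the place above $p$ belonging to $D_p$. Let $L/\mathbb Q_p$ be a finite extension, containing $\mu_p$, over which $\psi$ is defined.

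The ring $\mathcal O_L[[q]][1/pq]$ is factorial. Its unit group is $L^\times\times q^{\mathbb Z}\times\mathcal U$, where $\mathcal U=1+q\mathcal O_L[[q]]$. Pulling $\psi$ back along the point $(\mathrm{Tate}(q^M),q)$ of $Y$ therefore gives a class $f_\psi\in\mathcal U/\mathcal U^p$. Reduce its logarithmic derivative modulo the maximal ideal, and write
$$q\bar f_\psi'/\bar f_\psi=\sum_{n\ge1}a_n(\psi)q^n.$$
As for any logarithmic derivative in characteristic $p$, we have $a_p=a_1^p$.

Put $(\mathcal N_\ell f)(q)=\prod_{y^\ell=q}f(y)$. The isogenies of the Tate curve give
$$f_{T_\ell\psi}(q)=f_\psi(q^\ell)\cdot(\mathcal N_\ell f_{\langle\ell\rangle\psi})(q),\qquad f_{U_v^*\psi}=\mathcal N_vf_\psi .$$
Consequently
$$a_n(T_\ell\psi)=a_{n\ell}(\langle\ell\rangle\psi)+\ell a_{n/\ell}(\psi),\qquad a_n(U_v^*\psi)=a_{nv}(\psi).\tag{4.1}$$

Regard $V^*=\operatorname{Hom}(V,\mu_p)$ as a subgroup of $H^1(Y_{\overline{\mathbb Q}},\mu_p)$. On it $U_p^*=1$, so $a_1=a_1^p$. Thus $a_1$ is a $D_p$-invariant homomorphism $V^*\to\mathbb F_p$. It is evaluation at an element $x_0\in V$ on which $D_p$ acts by $\omega$.

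Suppose that $\psi\in V^*$ kills $k[G_{\mathbb Q}]x_0$. We must show that $\psi=0$.

**The cover has trivial expansion.** The set of such $\psi$ is stable under the Hecke operators and under $G_{\mathbb Q}$, and $a_1$ vanishes on it. By (4.1) and induction, all $a_n$ vanish on it. So $\bar f_\psi$ is a $p$-th power, and we may assume $f_\psi\equiv1\bmod\mathfrak m_L$.

If $f\equiv1\bmod\mathfrak m_L^i$ with $i\ge1$, then $\mathcal N_pf\equiv1\bmod\mathfrak m_L^{i+1}$, because the linear term of the product is divisible by $p$. This is Coleman's contraction property. Since $f_\psi=\mathcal N_pf_\psi$ in $\mathcal U/\mathcal U^p$, it follows that $f_\psi\in\mathcal U^p$.

Applying this to the conjugates of $\psi$ gives the same conclusion at every place above $p$. At the other finite places it is automatic, since there $\mathcal U=\mathcal U^p$.

**The cover is congruence.** Represent $\psi$ by a function $f$ whose divisor on $Y$ is divisible by $p$. After multiplying by a $p$-th power, we may assume that $f$ is regular on $Y$. Its expansion at the Tate point then has bounded denominators, and we scale it to be integral.

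Let $m$ be its order in $q$. We have shown that at every finite place, for $L$ large enough, $q^{-m}f$ is a $p$-th power in the fraction field of $\mathcal O_L[[q]]$. That ring is integrally closed. So $f^{1/p}$ has algebraic integer coefficients. By [CDT], the character $\psi:\Gamma_1(M)\to\mu_p$ has congruence kernel.

**The cover is trivial.** Let $o\in H$ be the class of a loop around $\infty$. Then $T_\ell o=(1+\ell\langle\ell\rangle)o$, so $(\ell-1)([\ell]-1)o\in IH$. Since $\theta$ and $\omega$ are nontrivial, the coefficient is a unit for some $\ell$. Hence
$$o\in IH.\tag{4.2}$$
So $\psi$ kills $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

The closure of $\Gamma_1(M)$ in $\mathrm{SL}_2(\widehat{\mathbb Z})$ is topologically generated by this matrix and $\left(\begin{smallmatrix}1&0\\M&1\end{smallmatrix}\right)$. Therefore $\psi$ is a multiple of the homomorphism $\left(\begin{smallmatrix}*&*\\Mn&*\end{smallmatrix}\right)\mapsto n\bmod p$. The operator $\langle a\rangle$ multiplies this homomorphism by $a^2$. Since $\theta\ne\omega^2$, we conclude that $\psi=0$. $\square$

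We next record the properties of $\operatorname{Eis}$. For $n$ prime to $6M$, the element $\mathfrak g^{n^2}/\langle n\rangle^*\mathfrak g$ is represented by a unit on $Y$ [Ka, §1]. We can choose $n$ with $n^2-[n]\in R^\times$. So $\operatorname{Eis}$ is an $R$-linear map $H\to R$, and $\operatorname{Eis}(sx)=\kappa(s)\operatorname{Eis}(x)$ for $s\in G_{\mathbb Q}$.

Siegel units satisfy the distribution relation $\mathfrak g(E/C,P)=\prod_{Q\in C}\mathfrak g(E,P+Q)$. It shows that $\operatorname{Eis}$ kills $IH$, and that
$$\operatorname{Eis}_M(\mathrm{pr}\,x)\text{ is the image of }\operatorname{Eis}_{Mv}(x)\text{ in }R_M.\tag{4.3}$$

Up to a monomial, $\mathfrak g(\mathrm{Tate}(q^M),q^a)$ is $\prod(1-q^i)$, taken over $i>0$ with $i\equiv\pm a\bmod M$. So the $k$-valued class obtained by reducing $(n^2-[n])\operatorname{Eis}$ has $a_1=-2(n^2-\theta(n))\neq0$. Hence $\operatorname{Eis}$ is onto.

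**Proposition 4.2.** *The kernel of $\operatorname{Eis}:\bar H\to R$ is $\bar H^+$, and $s\in G_{\mathbb Q}$ acts on it as $[s]$. There is an equivariant surjection $\beta:\mathcal G\to\bar H^+$ such that*
$$(g-1)x=\operatorname{Eis}(x)\,\beta(g)\qquad(g\in\mathcal G,\ x\in\bar H).\tag{4.4}$$

*Proof.* The Eichler–Shimura relation is
$$T_\ell=\mathrm{Fr}_\ell+\ell\langle\ell\rangle\mathrm{Fr}_\ell^{-1}.\tag{4.5}$$
Let $\dagger$ be the $R$-linear anti-involution of $R[G_{\mathbb Q}]$ with $s^\dagger=\kappa(s)[s]s^{-1}$. Extend $\kappa$ and $[\cdot]$ linearly. By (4.5) and Chebotarev's theorem, $a+a^\dagger$ acts on $\bar H$ as $\kappa(a)+[a]$ for every $a\in R[G_{\mathbb Q}]$.

By (H), there is $s_0\in D_p$ with $\kappa(s_0)-[s_0]\in R^\times$. Put
$$e_1=\frac{s_0-[s_0]}{\kappa(s_0)-[s_0]},\qquad e_2=1-e_1 .$$
These act on $\bar H$ as idempotents, and $e_1^\dagger$ acts as $e_2$. Taking $a=e_ise_i$ gives
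$$e_1se_1=\kappa(s)e_1,\qquad e_2se_2=[s]e_2\qquad\text{on }\bar H.$$

Since $e_1x_0=x_0$, Proposition 4.1 gives $e_1V=kx_0$. So $e_1\bar H$ is cyclic over $R$. The map $\operatorname{Eis}$ kills $e_2\bar H$ and is onto, so it is an isomorphism on $e_1\bar H$. Thus $\ker\operatorname{Eis}=e_2\bar H$. This submodule is Galois stable, and $s$ acts on it as $[s]$. Taking $s=\iota$ identifies it with $\bar H^+$. Formula (4.4) and the equivariance of $\beta$ follow.

On $\bar H/\beta(\mathcal G)$ the Galois action is abelian, so it commutes with $e_1$. By Proposition 4.1 and Nakayama's lemma, this Galois module is generated by $e_1\bar H$. So $e_2$ kills it, and $\beta$ is onto. $\square$

We also write $\beta$ for its composite with the surjection $\bar H^+\to\mathcal P$.

**Proposition 4.3.** *The map $\beta:\mathcal G\to\mathcal P$ is unramified. Hence $\beta=\Upsilon\rho$ for a unique $R$-linear surjection $\Upsilon:\mathcal K\to\mathcal P$.*

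*Proof.* Only primes $v\mid M$ need attention. Consider a weight two eigenform whose $U_v$-eigenvalue is a $p$-adic unit. The restriction of its Galois representation to $D_v$ has an unramified quotient on which Frobenius acts by that eigenvalue. This is [Ca] for $v\neq p$ and [Wi] for $v=p$.

Apply this fact, after a Fricke twist, to the localization of $H_1(X,\mathbb Z_p)_\theta$ at $I+\mathfrak m_R$. There $U_v^*$ is invertible, and hence semisimple by [CE]. We obtain
$$(g-\chi_1(g))(h-\chi_2(h))=0\qquad(g,h\in D_v).$$
Here $\chi_2$ is $[\cdot]$ times the unramified character $\mathrm{Fr}_v\mapsto U_v^*$, and $\chi_1\chi_2=\kappa[\cdot]$. Modulo $I$ we have $\chi_1=\kappa$ and $\chi_2=[\cdot]$.

Choose $x$ with $\operatorname{Eis}(x)=1$. Extend $\beta$ to the cocycle $\beta(s)=\kappa(s)^{-1}sx-x$, with values in $\mathcal P(\eta)$. The relation above, applied to $x$, becomes
$$(\eta(h)-1)\beta(g)=(\eta(g)-1)\beta(h)\qquad(g,h\in D_v).$$

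For $v=p$, take $h=s_0$. This shows that $\beta$ vanishes on $D_p\cap\mathcal G$.

For $v\ne p$, the relation says that $(\beta,\eta):D_v\to\mathcal P\rtimes R^\times$ has abelian image. Since $\mu_v\subset F$, the inertia group of $F_\infty$ has pro-$v$ image in $D_v^{\mathrm{ab}}$. So $\beta$ kills it. $\square$

## 5. The basic identity

Put
$$\delta=\delta_M=\varpi\beta-\rho:\ \mathcal G_M\to\mathcal K_M .$$
This homomorphism is equivariant, and we must show that it is zero. Proposition 3.1(c), (4.3) and (4.4) give
$$\mathrm N\circ\delta_{M'}=\delta_M\ \text{ on }\mathcal G_{M'}\qquad(M\mid M').\tag{5.1}$$

**Proposition 5.1.** *For every $g\in\mathcal G$ we have $c(g)\,\delta(g)=0$.*

*Proof.* Let $C^\infty$ be the set of cusps $\langle a\rangle\infty$, and put $Y'=Y\cup C^\infty$. An element $s\in G_{\mathbb Q}$ acts on $C^\infty$ by the diamond operator of its image in $\Delta_M$. Since $\theta\ne1$, there is $e\in H_1(Y',C^\infty;\mathbb Z_p)_\theta$ whose boundary is the $\theta$-part of $\infty$. By (4.2), the map $H\to\bar H$ factors through $H_1(Y',\mathbb Z_p)_\theta$.

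A power of $\langle a\rangle^*\mathfrak g/\mathfrak g$ is a morphism $Y'\to\mathbb G_m$ over $\mathbb Q$. Its value on $\partial e$ is the same power of $\sigma_au/u$. The Galois action on a path in $\mathbb G_m$ is given by the Kummer character of the ratio of its endpoints. Since $\sum_a[a]=0$ in $R$, we obtain
$$\operatorname{Eis}((g-1)e)=c(g).\tag{5.2}$$
This is the known realization of cyclotomic units as extension classes; see [S4].

Now consider the function
$$s\longmapsto\varpi\Big(\big(s+\kappa(s)[s]s^{-1}-\kappa(s)-[s]\big)e\Big)$$
on $\mathfrak G_M$. The argument of $\varpi$ is a closed cycle, so the function takes values in the finite group $\mathcal K$ and is locally constant.

At $s=\mathrm{Fr}_\ell$, its value is $(\ell-\sigma_\ell)\{u,\ell\}$, by (4.5) on $H_1(X,\text{cusps})$ and Proposition 3.1(a). By Chebotarev's theorem and Lemma 2.1, its value at $g$ is therefore $c(g)\rho(g)$.

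On the other hand, $g+g^{-1}-2=(g-1)(1-g^{-1})$. By (5.2) and (4.4), the value at $g$ is $c(g)\varpi\beta(g)$. $\square$

## 6. Removing the factor $c(g)$

**Proposition 6.1.** *Fix $\theta$, a finite set of primes $S\ni p$, an integer $h\ge1$, and the ring of integers $\mathcal O$ of a finite extension of $\mathbb Q_p$, with uniformizer $\pi$. There is a constant $C$ with the following property.*

*Let $M$ be a level whose set of prime divisors is $S$. Let $A=\mathcal O/\pi^m$, and let $\alpha:R_M\to A$ be a ring homomorphism, viewed also as a Galois character. Assume:*

1. *$\alpha(R_M)\supset p^hA$;*
2. *for each $v\in S$, the ideal $J_v=(\alpha(g)-1:g\in D_v)$ contains $p^h$.*

*Then $\pi^C f\circ\delta_M=0$ for every $\alpha$-linear map $f:\mathcal K_M\to A$.*

The proof occupies this section. Put $\nu=\operatorname{ord}_\pi(p^h)$, and write $\operatorname{len}$ for length over $\mathcal O$. Every ideal of $A$ is isomorphic to a quotient of $A$, so we may assume that the image of $f$ generates $A\ne0$. Choose $n$ with $p^nA=0$. By (5.1) we may multiply $M$ by a power of $p$, and so assume $p^n\mid M$.

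### 6.1. Good auxiliary levels

Let $Q=\ell_1\cdots\ell_r$ be a product of distinct primes $\ell_i\equiv1\pmod M$. Choose surjections $\chi_i:(\mathbb Z/\ell_i)^\times\to\mathbb Z/p^n$, viewed as Galois characters. Put
$$A_Q=A[t_1,\dots,t_r]/(t_1^2,\dots,t_r^2),\qquad \alpha_Q=\alpha\prod_i(1+\chi_it_i),\qquad \mathfrak t=(t_1,\dots,t_r).$$
Call $Q$ *good* if the following two conditions hold.

- **(G1)** Each $\chi_i$ is trivial on $D_v$ for every prime $v\mid MQ$ other than $\ell_i$.
- **(G2)** There is a class $b\in H^1(\mathfrak G_{MQ},A_Q(\alpha_Q\kappa^{-1}))$ whose restriction to $\mathcal G_{MQ}$ is unramified and is congruent to $f\rho_M$ modulo $\mathfrak t$.

The level $Q=1$ is good. Indeed, $\iota$ acts on $A(\alpha\kappa^{-1})$ as $-1$. So $\operatorname{Gal}(F_\infty/\mathbb Q)$ has no cohomology in this module, and $f\rho_M$ extends to $\mathfrak G_M$.

Define
$$\operatorname{Sel}(Q)=\{y\in H^1(\mathfrak G_{MQ},A(\alpha)):\ y|_{D_v}=0\text{ for }v\in S,\ \ y|_{D_{\ell_i}}\in A\chi_i\text{ for all }i\}.$$

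**Lemma 6.2.** *If $Q$ is good and $\lambda=\operatorname{len}\operatorname{Sel}(Q)$, then $\pi^{\lambda+|S|\nu}f\circ\delta_M=0$.*

*Proof.* Put $\mathcal H=H^2(\mathfrak G_{MQ},A_Q(\kappa\alpha_Q^{-1}))$. The formation of $H^2$ commutes with base change. By Lemma 2.2, the elements $\alpha_Q(c_{MQ}(g))$ therefore generate $\operatorname{Fitt}_{A_Q}\mathcal H$.

As a module over itself, $A_Q$ is isomorphic to its Pontryagin dual. Using (G1) and $\theta\neq1$, Poitou–Tate duality gives an exact sequence
$$0\to Z^\vee\to\mathcal H\to\bigoplus_{v\in S}A_Q/J_vA_Q\ \oplus\ \bigoplus_iA_Q/(t_i)\to0,\tag{6.1}$$
where $Z\subset H^1(\mathfrak G_{MQ},A_Q(\alpha_Q))$ consists of the classes that are trivial at all primes dividing $MQ$.

We have $A_Q[\mathfrak t]=t_1\cdots t_rA$, and no subquotient of $A_Q(\alpha_Q)$ has nonzero invariants. Hence
$$H^1(\mathfrak G_{MQ},A(\alpha))=H^1(\mathfrak G_{MQ},A_Q(\alpha_Q))[\mathfrak t].$$
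By (G1), the corresponding map on local cohomology is injective at $v\in S$, and has kernel $A\chi_i$ at $\ell_i$. So $Z[\mathfrak t]=\operatorname{Sel}(Q)$, and $\operatorname{Fitt}Z^\vee$ reduces to $\pi^\lambda A$ modulo $\mathfrak t$.

Put $C'=\lambda+|S|\nu$. We may assume $\pi^{C'}\neq0$ in $A$. The sequence (6.1) gives
$$\pi^{C'}t_1\cdots t_r\in\operatorname{Fitt}\mathcal H\subset t_1\cdots t_rA .$$
So $\alpha_Q(c_{MQ}(g))=c_0(g)\,t_1\cdots t_r$ for a homomorphism $c_0:\mathcal G_{MQ}\to A$ whose image is not contained in $\pi^{C'+1}A$.

By (G2) and the universal property of $\rho_{MQ}$, there is an $\alpha_Q$-linear map $\tilde f:\mathcal K_{MQ}\to A_Q$ lifting $f\circ\mathrm N$. Apply $\tilde f$ to Proposition 5.1 at level $MQ$. By (5.1) we get
$$c_0(g)\,f(\delta_M(g))=0\qquad(g\in\mathcal G_{MQ}).$$
Thus the homomorphism $\pi^{C'}f\delta_M$ vanishes outside a proper subgroup of $\mathcal G_{MQ}$, and hence on all of $\mathcal G_{MQ}$. By (2.1) it vanishes on $\mathcal G_M$. $\square$

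It remains to find a good $Q$ for which $\operatorname{Sel}(Q)$ has bounded length.

### 6.2. Adding a prime

Let $Q$ be good. Put $\mathfrak G=\mathfrak G_{MQ}$, $W=A_Q(\alpha_Q\kappa^{-1})$ and $W^*=\operatorname{Hom}(W,\mu_{p^n})$. Complex conjugation acts as $-1$ on $W$ and on $\mu_{p^n}$, and trivially on $W^*$.

Represent the class in (G2) by a cocycle $b$ with $b(\iota)=0$. Consider the finitely many cocycles $z:\mathfrak G\to W^*$ for which $b\cup z$ is a coboundary. They satisfy $z(\iota)=0$. For each of them, choose a cochain $w_z:\mathfrak G\to\mu_{p^n}$ with $w_z(\iota)=0$ and $dw_z=b\cup z$. Explicitly,
$$w_z(gg')=w_z(g)+g\,w_z(g')-\langle b(g),g\,z(g')\rangle.\tag{6.2}$$

Let $N\subset\mathfrak G$ be the subgroup fixing $\mu_{MQ}$. It acts trivially on all our modules. Let $N_b$ be the kernel of $b$ on $N$. By (6.2), each $w_z$ is a homomorphism on $N_b$. Let $N_1\subset N_b$ be the common kernel of the $w_z$ and of the Kummer characters modulo $p^n$ of the primes dividing $MQ$. It is an open subgroup of $\mathfrak G$.

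**Lemma 6.3.** *If $\ell\nmid MQ$ has a Frobenius element in $N_1$, then $Q\ell$ is good.*

*Proof.* We have $\ell\equiv1\pmod{MQ}$, and every prime dividing $MQ$ is a $p^n$-th power modulo $\ell$. This gives (G1). Let $\chi$ be the new character and $t$ the new variable. Take $D_\ell$ to be the decomposition group of the given Frobenius element.

A cochain $b+tb_1$ on $\mathfrak G_{MQ\ell}$ is a cocycle for $\alpha_{Q\ell}\kappa^{-1}$ exactly when $db_1=-\chi\cup b$. For $v\mid MQ$ we have $\chi|_{D_v}=0$, so $b_1|_{D_v}$ is then a cocycle. We claim that $b_1$ can be chosen so that
$$b_1|_{D_v}\text{ is cohomologous to an integer multiple of }b|_{D_v}\text{ for every }v\mid MQ.\tag{6.3}$$

For a set $\Sigma$ of primes dividing $MQ\ell$, write $H^i_\Sigma$ for the cohomology of
$$\operatorname{Cone}\Big(C^\bullet(\mathfrak G_{MQ\ell},-)\to\bigoplus_{v\in\Sigma}C^\bullet(D_v,-)\Big)[-1].$$
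Take $\Sigma=\{v:v\mid MQ\}$. Poitou–Tate duality [Ne, §6.3] gives a perfect pairing
$$H^2_\Sigma(W)\times H^1_{\{\ell\}}(W^*)\to H^3_{\Sigma\cup\{\ell\}}(\mu_{p^n})=\mathbb Z/p^n .$$
The claim says that the class $(\chi\cup b,0)\in H^2_\Sigma(W)$ lies in the subgroup generated by the images of the local classes $b|_{D_v}$. It therefore suffices to show that it pairs trivially with each $(z,z_\ell)\in H^1_{\{\ell\}}(W^*)$ for which $b\cup z$ is locally trivial at all $v\in\Sigma$.

Since $D_\ell$ acts trivially on $W^*$, such a cocycle $z$ vanishes on $D_\ell$. So it comes from $\mathfrak G$. The group $H^2(\mathfrak G,\mu_{p^n})=\operatorname{Br}(\mathbb Z[1/MQ])[p^n]$ injects into the local groups at $\Sigma$. Hence $b\cup z=dw_z$.

Because $b|_{D_\ell}=0$, the product of the two classes is represented by $(\chi\cup b\cup z,0)$. Now $\chi\cup b\cup z=-d(\chi\cup w_z)$. The cochain $\chi\cup w_z$ vanishes on $D_v$ for $v\in\Sigma$, because $\chi$ does. It vanishes on $D_\ell$, because $w_z$ does. So the product is zero, and (6.3) is proved.

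Put $\tilde b=b+tb_1$. By (6.3) and (G2), its restriction to $\mathcal G_{MQ\ell}$ is unramified above $MQ$.

On the inertia group at $\ell$, the cocycle $\tilde b$ factors through the tame pro-$p$ quotient. Let $\tau$ generate that quotient, with $\chi(\tau)=1$. Then
$$\tilde b(\tau^{p^n})=\sum_{i=0}^{p^n-1}(1+it)\,\tilde b(\tau)=0 .$$
The inertia group of $\mathcal G_{MQ\ell}$ maps into the closed subgroup generated by $\tau^{p^n}$. This proves (G2). $\square$

The next lemma shows that the condition $\mathrm{Fr}_\ell\in N_1$ leaves enough freedom. By (G2) and (2.1), we can fix $g_0\in N$ with $b(g_0)\in A_Q^\times$.

**Lemma 6.4.**

(a) *A nonzero class $y\in H^1(\mathfrak G,(A/\pi)(\alpha))$ does not vanish on $N_1$.*

(b) *Let $B$ be a finite $A$-module. If $y^*\in H^1(\mathfrak G,B(\kappa\alpha^{-1}))$ vanishes on $N_1$ and at $g_0$, then $p^hy^*=0$.*

*Proof.* In both cases restriction to $N$ is injective, because $\mathfrak G/N$ is abelian and the residual character is nontrivial.

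For $g\in N$, our normalizations and (6.2) give
$$b(\iota g\iota)=-b(g),\qquad w_z(\iota g\iota)=-w_z(g),\qquad z(\iota g\iota)=z(g).$$
So $\iota$ acts by inversion on $N/N_b$ and on $N_b/N_1$. The homomorphism $y|_N$ is $\iota$-invariant. If it vanishes on $N_1$, it therefore vanishes on $N_b$, and then on $N$. This proves (a).

For (b), let $N_2\subset N_b$ be the common kernel of the cocycles $z$. It is normal in $\mathfrak G$. By (6.2), the $w_z$ restrict to $\mathfrak G$-equivariant homomorphisms $N_2\to\mu_{p^n}$. The same holds for the Kummer characters. So $\mathfrak G$ acts on $N_2/(N_2\cap N_1)$ by $\kappa$. Since $\theta\ne1$, it follows that $y^*$ vanishes on $N_2$.

Next, $\iota$ acts trivially on $N_b/N_2$, and as $-1$ on $B(\kappa\alpha^{-1})$. So $y^*$ vanishes on $N_b$.

Thus $y^*|_N$ factors through an additive $\mathfrak G$-equivariant map on $b(N)\subset A_Q$. The kernel of this map contains the unit $b(g_0)$, and is stable under the ring generated by the values of $\alpha_Q$. By assumption 1 of Proposition 6.1, that ring contains $p^hA_Q$. So the kernel contains $p^hA_Q$, and $p^hy^*=0$. $\square$

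### 6.3. Shrinking the Selmer group

Put $j=(|S|+2)\nu+1$ and $\lambda_i(Q)=\operatorname{len}\operatorname{Sel}(Q)[\pi^i]$.

**Lemma 6.5.** *If $Q$ is good and $\pi^{j-1}\operatorname{Sel}(Q)\ne0$, then there is a good level $Q\ell$ with $\lambda_j(Q\ell)<\lambda_j(Q)$.*

*Proof.* Choose $y\in\operatorname{Sel}(Q)$ with annihilator $\pi^j\mathcal O$. Its existence gives
$$\lambda_j(Q)\ge\lambda_\nu(Q)+j-\nu.\tag{6.4}$$

Put $B=A[\pi^j](\alpha)$. The group $\operatorname{Sel}(Q)[\pi^j]$ is a Selmer group for $B$. Its local condition at $\ell_i$ is $B\chi_i$. At $v\in S$ it is
$$L_v=\ker\big(H^1(D_v,B)\to H^1(D_v,A(\alpha))\big).$$
Since $A(\alpha)/B$ embeds in $A(\alpha)$, the long exact sequence gives $\operatorname{len}L_v\le\operatorname{len}H^0(D_v,B)$.

Let $\mathcal S^*\subset H^1(\mathfrak G,B^*)$ be the dual Selmer group, where $B^*=\operatorname{Hom}(B,\mu_{p^n})$. Its condition at $\ell_i$ is $B^*\chi_i$. As $\alpha$ is even, the Greenberg–Wiles formula gives
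$$\operatorname{len}\mathcal S^*=\lambda_j(Q)+j+\sum_{v\in S}\big(\operatorname{len}H^0(D_v,B)-\operatorname{len}L_v\big)\ \ge\ \lambda_j(Q)+j.$$
So the submodule $\mathcal S_0^*$ of classes vanishing at $g_0$ has length at least $\lambda_j(Q)$.

Apply the same formula to $A[\pi^\nu](\alpha)$, with the zero condition at $S$. That Selmer group lies in $\operatorname{Sel}(Q)[\pi^\nu]$, and its dual Selmer group contains $\mathcal S^*[\pi^\nu]$. Using (6.4), we get
$$\operatorname{len}\mathcal S^*[\pi^\nu]\le\lambda_\nu(Q)+(|S|+1)\nu<\lambda_j(Q).$$
Hence there is $y^*\in\mathcal S_0^*$ with $p^hy^*\ne0$.

By Lemma 6.4, neither $\pi^{j-1}y$ nor $y^*$ vanishes on $N_1$. A group is not the union of two proper subgroups. So Chebotarev's theorem gives a prime $\ell$ such that
$$\mathrm{Fr}_\ell\in N_1,\qquad y(\mathrm{Fr}_\ell)\text{ generates }B,\qquad y^*(\mathrm{Fr}_\ell)\ne0 .$$
By Lemma 6.3, $Q\ell$ is good.

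Consider localization at $\ell$,
$$\operatorname{Sel}(Q\ell)[\pi^j]\to B\chi .$$
Its kernel consists of the classes in $\operatorname{Sel}(Q)[\pi^j]$ that vanish at $\mathrm{Fr}_\ell$, so it has length $\lambda_j(Q)-j$. By global reciprocity, its image is orthogonal to the nonzero unramified class $y^*|_{D_\ell}$. The local pairing between $B\chi$ and the unramified classes is perfect, so the image has length less than $j$. $\square$

*Proof of Proposition 6.1.* Start with $Q=1$ and apply Lemma 6.5 as long as possible. We reach a good $Q$ with $\pi^{j-1}\operatorname{Sel}(Q)=0$. Then
$$\operatorname{len}\operatorname{Sel}(Q)=\lambda_j(Q)\le\lambda_j(1)\le jd,\qquad d=\dim H^1(\mathfrak G_M,\overline{\mathbb F}_p(\theta)).$$
The number $d$ depends only on $S$ and $\theta$. By Lemma 6.2, we may take $C=jd+|S|\nu$. $\square$

## 7. Proofs of the main results

*Proof of Theorem A.* By (2.2), $\mathcal K_\infty=\varprojlim_r\mathcal K_{Mp^r}$ is a direct summand of $\mathfrak X^-(1)$. It is finitely generated over $\mathbb Z_p$ by the Ferrero–Washington theorem, and it has no nonzero finite submodule [Wa, Thm. 7.15 and Prop. 13.28]. So it is free over $\mathbb Z_p$. By (5.1), the maps $\delta_{Mp^r}$ define a homomorphism $\mathcal G\to\mathcal K_\infty$. Suppose that it has a nonzero value $y$.

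Write $\operatorname{Gal}(F_\infty/\mathbb Q)=\Delta\times\gamma^{\mathbb Z_p}$ with $\Delta$ finite. Choose a $\overline{\mathbb Q}_p$-valued character $\alpha_\infty$ such that $y$ has a nonzero component in the generalized $\alpha_\infty$-eigenspace. Let $\mathcal O$ be the ring of integers of the field generated over $\mathbb Q_p$ by its values. Put $a=\alpha_\infty(\gamma)$. This is not a root of unity, because the groups $\mathcal K_{Mp^r}$ are finite.

By the Jordan normal form, there is an equivariant map
$$\phi:\mathcal K_\infty\to\mathcal O[T]/(T^i)\qquad\text{with }\phi(y)\ne0,$$
where $\Delta$ acts on the target by $\alpha_\infty$ and $\gamma$ acts by $a+T$.

For $k\geq1$, substitute $T=p^k$. This gives a map $f_k:\mathcal K_\infty\to\mathcal O/p^{ki}$. It is equivariant for the character $\alpha_k$ with $\alpha_k|_\Delta=\alpha_\infty|_\Delta$ and $\alpha_k(\gamma)=a+p^k$. By (2.2), it factors through some $\mathcal K_{Mp^r}$.

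The assumptions of Proposition 6.1 hold with one value of $h$ for all large $k$:

1. The values of $\alpha_k$ generate the order $\mathbb Z_p[\alpha_\infty(\Delta),a]$ of $\mathcal O$, which does not depend on $k$.
2. Each $D_v$ has open image in $\operatorname{Gal}(F_\infty/\mathbb Q)$, so the image contains some $\gamma^{p^e}$. As $k\to\infty$, $\alpha_k(\gamma^{p^e})$ tends to $a^{p^e}\ne1$.

Hence there is a constant $C$ such that
$$\pi^C\cdot\phi(y)(p^k)\equiv0\pmod{p^{ki}}\qquad\text{for all large }k.$$
But $\phi(y)$ is a nonzero polynomial of degree less than $i$. So the $p$-adic valuation of $\phi(y)(p^k)$ is at most $k(i-1)+O(1)$. This is a contradiction.

Thus $\delta_M=0$, that is, $\varpi\Upsilon\rho=\rho$. Since $\rho$ is onto, $\varpi\Upsilon=1$. Since $\Upsilon$ is onto by Proposition 4.3, the two maps are inverse isomorphisms. $\square$

By Proposition 3.1(c), these isomorphisms are compatible as the level varies. So they pass to the limit over the tower $Mp^r$.

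**Remark 7.1.** The universal sign fixed in §2 is that of Fukaya and Kato. Otherwise, their identity $\xi'\Upsilon\varpi=\xi'$ and Theorem A would give $2\xi'=0$ on $\mathcal K_\infty$ in every case. This fails for the irregular component at $p=37$, where $\mathcal K_\infty\cong\mathbb Z_p$ and $\xi$ has a simple zero.

*Proof of Corollary B.* For $M=p^r$, each even $\theta$ is an even power of $\omega$, so it differs from $\omega$ on $D_p$. If $\theta\ne1,\omega^2$, apply Theorem A.

For $\theta=1$ and $\theta=\omega^2$, formula (2.2) still holds. It involves the $\omega^{-1}$- and $\omega$-eigenspaces of $\mathfrak X$. These vanish, because the corresponding eigenspaces of the $p$-class group of $\mathbb Q(\mu_p)$ vanish [Wa, §6.3]. So $\mathcal K=0$ in both cases. $\square$

*Proof of Corollary C.* The character $\theta$ is nontrivial and unramified at $p$, so it satisfies (H) at level $Mp$. The map $\mathrm{pr}:H_1(X_1(Mp),\mathbb Z_p)\to H_1(X_1(M),\mathbb Z_p)$ is onto by Ihara's lemma [Ri]. It commutes with the Hecke operators away from $p$. From the definitions,
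$$\mathrm{pr}_1U_p^*=\langle p\rangle^{-1}T_p\,\mathrm{pr}_1-\mathrm{pr}_2,\qquad \mathrm{pr}_2U_p^*=p\langle p\rangle^{-1}\mathrm{pr}_1 .$$
Hence $\mathrm{pr}\,(U_p^*-1)=\langle p\rangle^{-1}(T_p-p-\langle p\rangle)\mathrm{pr}_1$, and $\mathrm{pr}$ induces a surjection $\mathcal P_{Mp}\to\mathcal P_M$.

The norm $\mathcal K_{Mp}\to\mathcal K_M$ is an isomorphism, since the degree $p-1$ is prime to $p$. By Proposition 3.1(c) and Theorem A, $\varpi_M\circ\mathrm{pr}$ is an isomorphism. So $\varpi_M$ is one too. $\square$
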